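# Endoscopic transfer commutes with excursion operators over local function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a local field of characteristic $p$, and let $H$ be an endoscopic group. We prove that Langlands–Shelstad transfer commutes with excursion operators of Genestier–Lafforgue and Fargues–Scholze. When $H$ splits over a cyclic extension we obtain all excursion operators, which is Haines's $\mathfrak Z$-transfer conjecture for $(G,H)$. For arbitrary $H$ we obtain a subalgebra containing all trace functions. There is no restriction on $p$, on depth, or on ramification. We deduce character identities, and Kottwitz's conjecture on Deligne–Lusztig functions in every characteristic $p$ for large residue fields.

## 1. Introduction

Kazhdan and Varshavsky [KV1] computed the endoscopic transfer of Deligne–Lusztig functions. Their formula and the fundamental lemma are instances of one principle: transfer, which is defined by orbital integrals, should realize functoriality along ${}^LH\to{}^LG$. Its precise form is the $\mathfrak Z$-transfer conjecture [Hai, §6.2] (see also [SS, §6], [BKV]): *transfer is linear over the ring of functions on semisimple $L$-parameters*. We study this conjecture for standard endoscopy in positive characteristic.

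### 1.1. The theorem

Let $F$ be a local field of characteristic $p$. Fix $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $G$ be connected reductive over $F$, with quasi-split inner form $G^*$ and absolute Weyl group $\Omega$.

An *endoscopic datum* $\mathfrak e=(H,s,\eta)$ consists of a quasi-split group $H$, a Galois-invariant $s\in Z(\hat H)$, and an $L$-embedding $\eta:{}^LH\to{}^LG$ identifying $\hat H$ with $Z_{\hat G}(s)^0$. Let $E/F$ be the splitting field of $H$. It also splits $G^*$.

Orbital integrals $O_\delta$ are normalized by the square root of the Weyl discriminant, and the transfer factor $\Delta$ omits $\Delta_{IV}$. For strongly $G$-regular $\gamma\in H(F)$, put
$$O^{\mathfrak e}_\gamma(f)=\sum_\delta\Delta(\gamma,\delta)O_\delta(f).$$
Functions $f\in C_c^\infty(G(F))$ and $f^H\in C_c^\infty(H(F))$ *match* if $O^{\mathfrak e}_\gamma(f)$ equals the stable orbital integral $SO_\gamma(f^H)$ for all such $\gamma$.

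Genestier and Lafforgue [GL] attach a semisimple parameter $\phi_\pi:W_F\to{}^LG$ to every irreducible smooth representation $\pi$. By [LH] it is the Fargues–Scholze parameter [FS]. An *excursion function* is a function
$$z(\phi)=P(\phi(w_1),\dots,\phi(w_n)),$$
where $w_i\in W_F$ and $P$ is a regular function on $\prod_i\hat Gw_i$ invariant under simultaneous conjugation by $\hat G$. It defines elements $z_G$ and $z_H$ of the Bernstein centers of $G(F)$ and $H(F)$. They act on irreducible representations $\pi$ and $\pi'$ by $z(\phi_\pi)$ and $z(\eta\circ\phi_{\pi'})$.

Call $z$ *cyclic* if the images of the $w_i$ in $\mathrm{Gal}(E/F)$ generate a cyclic group.

**Theorem A.** *Let $G$, $\mathfrak e$ and $p$ be arbitrary, and let $z$ be cyclic. If $f$ and $f^H$ match, then $z_G*f$ and $z_H*f^H$ match.*

If $E/F$ is cyclic, every $z$ is cyclic. On finitely many components of the variety of semisimple parameters, every regular function is an excursion function [FS, VIII.3]. So Theorem A is then the full conjecture. This covers all unramified $H$. It also covers every $H$ when $G^*$ is split, almost simple and not of type $D_{2n}$, since $\mathrm{Gal}(E/F)$ then embeds in the cyclic group $\pi_1(\hat G)$.

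For arbitrary $H$, all trace functions $\operatorname{tr}(\phi(w)\mid V)$ are cyclic. These are the functions used in the test function conjectures of [Hai] and [SS].

### 1.2. Consequences

Taking $H=G^*$ shows that $z_G$ preserves the vanishing of stable orbital integrals and is compatible with transfer between inner forms. For general $H$ we obtain character identities.

For a semisimple parameter $\phi$ of $H$, let $\Pi_\phi$ be the set of irreducible representations $\pi$ of $G(F)$ with $z(\phi_\pi)=z(\eta\circ\phi)$ for all cyclic $z$. If $E/F$ is cyclic, this is the Fargues–Scholze packet of $\eta\circ\phi$.

**Corollary B.** *Assume $G(F)$ has compact center. Let $\Theta$ be a finite linear combination of irreducible characters of $H(F)$ with parameter $\phi$. Assume $\Theta$ is stable, that is, it kills every function whose strongly regular stable orbital integrals vanish. Then there are $c_\pi\in\mathbb C$ such that*
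$$\Theta(f^H)=\sum_{\pi\in\Pi_\phi}c_\pi\operatorname{tr}\pi(f)$$
*for all matching pairs with $f$ supported on the elliptic strongly regular set. For each $f$ the sum is finite.*

Next let $G$ and $H$ be split, with the obvious $\eta$, and let $\mathbb F_q$ be the residue field of $\mathcal O\subset F$. Let $j:\bar T\to G_{\mathbb F_q}$ be an embedding of a maximal torus and $\theta$ a character of $\bar T(\mathbb F_q)$. Write $R^G_j(\theta)$ for the Deligne–Lusztig character, inflated to $G(\mathcal O)$ and extended by zero.

**Corollary C.** *There is $q_0$, depending only on the root datum of $G$, such that for every $p$ and every $q\ge q_0$, the function $R_j^G(\theta)$ matches $\sum_{j'}R^H_{j'}(\theta)$. Here $j'$ runs over the conjugacy classes of embeddings $\bar T\to H_{\mathbb F_q}$ related to $j$.*

For $\theta=1$ this is Kottwitz's conjecture. The formula is proved in [KV1] for $p$-adic fields under hypotheses that include $p\nmid|\Omega|$. Here $p=2$ is allowed.

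### 1.3. Previous results

- The spherical case of the conjecture is the fundamental lemma. It is due to Ngô, Waldspurger and Hales [Ngo, Wa2, Ha2] in characteristic zero, and to Bartling–Ito [BI] in arbitrary positive characteristic.
- For $H=G^*$ and $p$-adic fields, the conjecture is a theorem of Hansen [Han].
- For elliptic parameters, Fu [Fu] proved stability, and Kazhdan–Varshavsky [KV2] obtained an endoscopic decomposition of Fargues–Scholze packets. These results do not involve the excursion operators of $H$.
- For many $p$-adic classical groups, the parameters have been compared with those of the endoscopic classification; see [DHKZ].
- For tame groups with $p\nmid|\Omega|$, Cotner–Feng [CF] compute the parameters on inertia, and completely in many cases.
- Base change analogues are known for principal series blocks [Ji, Li].

To my knowledge, no earlier result treats general pairs $(G,H)$ on all Bernstein components over any non-archimedean field.

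Three things are not proved here: the case of characteristic zero, the case of non-cyclic $z$, and the existence of a transfer for every $f$. The proof uses neither that existence nor the local integrability of characters.

### 1.4. Method

We globalize and show that, on the relevant automorphic spectra of both groups, $z$ equals a single spherical Hecke operator at other places. The fundamental lemma then applies. Comparing simple trace formulas and isolating one class follows Hales [Ha2] and Waldspurger [Wa1].

Hecke eigenvalues do not determine a global parameter [Bl], so this equality fails in general. We prove it in families when the monodromy, enlarged by a maximal torus, is connected (§3). We then build test functions that see only such parameters and still isolate one stable class (§5).

## 2. Results used

We write $\Gamma_k$, $W_k$, $I_k$ for the Galois, Weil and inertia groups, and $(\cdot)^D$ for the Pontryagin dual. Class field theory, the Satake isomorphism and transfer factors are normalized compatibly, as in [KS]. Related tori carry corresponding measures, and hyperspecial subgroups have volume 1.

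**(P) Parameters** ([GL, Théorème 0.1 and its non-split version], [Laf]). The map $\pi\mapsto\phi_\pi$ is compatible with normalized parabolic induction, unramified twists, class field theory and Satake parameters.

Let $M$ be reductive over a global function field $K$, and let $\Pi$ be cuspidal with central character of finite order. Then there is a continuous $L$-homomorphism $\Gamma_K\to{}^LM$, defined over a finite extension of $\mathbb Q_\ell$ and unramified almost everywhere, whose restriction to each $W_{K_x}$ has semisimplification $\phi_{\Pi_x}$.

**(T) Transfer factors** ([LS], [Ha1]; for function fields, [D1], [D2]).

1. $\Delta$ is locally constant and is nonzero exactly on related pairs. For $\delta'$ stably conjugate to $\delta$, we have $\Delta(\gamma,\delta')=\Delta(\gamma,\delta)\langle\mathrm{inv}(\delta,\delta'),s\rangle$. (Some conventions replace $s$ by $s^{-1}$.)
2. $\Delta$ is compatible with descent to Levi subgroups. Twisting $\eta$ by an unramified cocycle in $Z(\hat H)$ multiplies $\Delta$ by the corresponding character of $H$.
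3. For unramified data, the canonically normalized factor is 1 on related pairs of integral elements with $G$-regular reduction.
4. For global data, the local factors can be normalized so that they are canonical almost everywhere and have product 1 on rational related pairs.

**(FL) Fundamental lemma** ([BI, Theorem 7.4]). For unramified data over any local function field, a spherical function $h$ matches the spherical function $b(h)$ whose Satake transform is the pullback along $\eta$ of that of $h$.

**(C) Galois cohomology** ([Ko]; for function fields, [BK]). Let $M$ be connected reductive over $K$. There are functorial bijections $H^1(K_x,M)\cong\pi_0(Z(\hat M)^{\Gamma_{K_x}})^D$ and an exact sequence
$$H^1(K,M)\to\bigoplus_xH^1(K_x,M)\to\pi_0(Z(\hat M)^{\Gamma_K})^D.$$
The kernel $\ker^1(K,M)$ of the first map is dual to $\ker^1(K,Z(\hat M))$. Also, in a quasi-split group, every strongly regular geometric class defined over the ground field has a rational point [Gi].

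**(D) Spectral density** ([HL]). A function with trace zero in every irreducible representation is a sum of commutators, so its orbital integrals vanish.

Finally, the conjugation map $G/T\times T\to G$ is étale on the strongly regular set. Hence every locally constant, compactly supported function on strongly regular classes is the orbital integral of a function supported on those classes. In particular, functions with strongly regular support have transfers.

## 3. When excursion functions are Hecke functions

In this section $K_E/K$ is a finite Galois extension of global function fields, and $\mathcal G=\hat G\rtimes\mathrm{Gal}(K_E/K)$ for a pinned action. Let $\hat T\subset\hat G$ be the torus of the pinning. Normalize $\deg:W_K\to\mathbb Z$ so that $\deg\mathrm{Fr}_x=\deg x$.

A *family* is a pair $(\sigma_i,Y_i)$, where $\sigma_i:\Gamma_K\to\mathcal G$ is a continuous $L$-homomorphism, defined over a finite extension of $\mathbb Q_\ell$ and unramified almost everywhere, and $Y_i\subset\hat G$ is a torus centralizing its image. Its members are
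$$\sigma_{i,a}(w)=a^{\deg w}\sigma_i(w),\qquad a\in Y_i,\ w\in W_K.$$

Fix finitely many families, unramified outside a finite set $\Sigma$. Put $B=\prod_i\mathbb C[Y_i]$, and let $\sigma:W_K\to\mathcal G(B)$ be the universal member. Let $B_0\subset B$ be the subalgebra generated by the $P(\sigma(\mathrm{Fr}_x))$, for $x\notin\Sigma$ and $P\in\mathbb C[\mathcal G]^{\hat G}$.

**Lemma 3.1.** *$B_0$ is finitely generated and $B$ is finite over it. Moreover, $P(\sigma(w))\in B_0$ for all $w\in W_K$ and $P\in\mathbb C[\mathcal G]^{\hat G}$.*

*Proof.* Fix $x\notin\Sigma$ and a faithful self-dual representation of $\mathcal G$. Over $Y_i$, the eigenvalues of $\sigma(\mathrm{Fr}_x)$ are nonzero multiples of $\chi^{\deg x}$, where $\chi$ runs over the weights of $Y_i$. So $B$ is finite over the finitely generated subalgebra of $B_0$ coming from $x$. This gives the first sentence.

By Krull's intersection theorem for $B/B_0$, it suffices to show that $\Lambda(P(\sigma(w)))=0$ for every linear form $\Lambda$ on $B$ killing $B_0+\mathfrak m^nB$, where $\mathfrak m\subset B_0$ is maximal.

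On $Y_i$ we can write
$$P(\sigma(w))=\sum_\chi\chi^{\deg w}P_\chi(\sigma_i(w))$$
with finitely many characters $\chi$ and regular functions $P_\chi$. Since $B/\mathfrak m^nB$ is finite-dimensional, $k\mapsto\Lambda(\chi^k)$ is an exponential polynomial. Polynomials in $\deg w$, and $u^{\deg w}$ for an $\ell$-adic unit $u$, extend continuously to $\Gamma_K$. Grouping terms by absolute value gives
$$\Lambda(P(\sigma(w)))=\sum_j\beta_j^{\deg w}c_j(w),\qquad|\beta_1|_\ell>|\beta_2|_\ell>\cdots,$$
with each $c_j$ continuous on $\Gamma_K$.

The left side vanishes on Frobenius elements outside $\Sigma$. By Chebotarev's theorem, every element of $\Gamma_K$ is a limit of such elements with degrees tending to infinity. Dividing by $\beta_1^{\deg w}$ gives $c_1=0$. Inductively, all $c_j$ vanish. ∎

The next result passes from one variable to several. The modules $M_\alpha$ in its proof are analogous to the entries of the generalized matrix algebras of [BC].

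**Proposition 3.2.** *Let $B_0\subset B$ be any finite extension of finitely generated $\mathbb C$-algebras. Let $\Xi\subset\hat G(B)\rtimes\mathrm{Gal}(K_E/K)$ be a subgroup containing $\hat T(\mathbb C)$, and put $\Xi_0=\Xi\cap\hat G(B)$. Assume:*

*(a) $P(g)\in B_0$ for all $g\in\Xi$ and $P\in\mathbb C[\mathcal G]^{\hat G}$;*

*(b) at each closed point of $\operatorname{Spec}B$, the image of $\Xi_0$ has connected Zariski closure.*

*Then $P(g_0,\dots,g_r)\in B_0$ for all $g_0\in\Xi$, all $g_1,\dots,g_r\in\Xi_0$, and all $P\in\mathbb C[\mathcal G^{r+1}]^{\hat G}$.*

*Proof.* Localize at a maximal ideal of $B_0$, and choose a closed point $y$ of $\operatorname{Spec}B$ above it. An element of $B_0$ is now a unit exactly when it is nonzero at $y$.

For $\lambda\in X^*(\hat T)$, let $V_\lambda$ be the irreducible representation of $\hat G$ with extremal weight $\lambda$. Let $p_\lambda$ be the projector onto its line of weight $\lambda$.

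**Step 1: root modules.** Let $\mathfrak L\subset\hat{\mathfrak g}\otimes B$ be the Lie $B_0$-algebra generated by $\mathrm{Ad}(\Xi)\hat{\mathfrak t}$. It is stable under $\Xi$, and in particular under $\hat T(\mathbb C)$. So
$$\mathfrak L=\mathfrak L_0\oplus\bigoplus_\alpha M_\alpha X_\alpha,$$
with root vectors $X_\alpha$ and $B_0$-submodules $M_\alpha\subset B$.

The $B_0$-span $\mathcal A_\lambda$ of $\Xi_0$ in $\mathrm{End}(V_\lambda)\otimes B$ is an algebra. It contains $p_\lambda$. It also contains the image of $\mathfrak L$, because the span of a torus contains its Lie algebra.

Suppose $g\in\Xi$ lies in a component of $\mathcal G$ that preserves the isomorphism class of $V_\lambda$. After choosing an intertwiner, that component acts on $V_\lambda$, and the trace is a $\hat G$-invariant function on it. By (a),
$$\operatorname{tr}(ag\mid V_\lambda)\in B_0\qquad(a\in\mathcal A_\lambda).\tag{1}$$
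Taking $g=1$ and $a=p_\lambda X$ with $X\in\mathfrak L_0$ shows that $\mathfrak L_0=\hat{\mathfrak t}\otimes B_0$. Taking brackets gives
$$M_\alpha M_{-\alpha}\subset B_0,\qquad M_\alpha M_\beta\subset M_{\alpha+\beta}\ \text{ if }\alpha+\beta\text{ is a root}.\tag{2}$$

Let $\mathcal M_\mu$ be the $B_0$-span of the products $c_1\cdots c_k$ with $k\ge0$, $c_i\in M_{\alpha_i}$ and $\sum\alpha_i=\mu$. Fix an inner product on $X^*(\hat T)\otimes\mathbb R$ invariant under the Weyl and Galois groups. By (2), a product can be shortened whenever two of its roots have negative inner product. This always occurs in a nonempty family of roots with sum zero. Hence $\mathcal M_0=B_0$.

**Step 2: coordinates of one element.** A regular function $\varphi$ on a component of $\mathcal G$ has *type* $(\mu,\lambda)$ if
$$\varphi(tgt^{-1})=\mu(t)\varphi(g),\qquad\varphi(gt)=\lambda(t)\varphi(g)\qquad(t\in\hat T).$$
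Such functions span all regular functions.

For regular $X\in\hat{\mathfrak t}$, the map $g\mapsto\mathrm{Ad}(g)X$ is a closed embedding of each component of $\mathcal G/\hat T$ into $\hat{\mathfrak g}$. So a function of type $(\mu,0)$ is a polynomial of weight $\mu$ in the coordinates of $\mathrm{Ad}(g)X$. Its values on $\Xi$ therefore lie in $\mathcal M_\mu$.

For $g\in\hat G$, put $m_\lambda(g)=\operatorname{tr}(p_\lambda g\mid V_\lambda)$. Let $\mathcal U\subset\hat G$ be the set where all $m_\lambda$, and all diagonal coefficients of $\mathrm{Ad}(g)$ on root vectors, are nonzero. It contains 1. It is open, because $m_{\lambda+\lambda'}=m_\lambda m_{\lambda'}$ for $\lambda,\lambda'$ in the same closed chamber.

Let $n\in\mathcal G(\mathbb C)$ normalize $\hat T$. Call $g\in\Xi$ *$n$-good* if $n^{-1}g(y)\in\mathcal U$. Fix such a $g$ and put $\tau_\lambda=m_\lambda(n^{-1}g)$. This is the value of a function of type $(n\lambda-\lambda,\lambda)$. So $\tau_\lambda\tau_{-\lambda}$ lies in $\mathcal M_0=B_0$, and it is a unit. Multiplying by $\tau_{-\lambda}$, we find that
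$$\varphi(g)\in\mathcal M_{\mu+\lambda-n\lambda}\,\tau_\lambda\qquad\text{for }\varphi\text{ of type }(\mu,\lambda).\tag{3}$$

In particular, if $\varphi$ has type $(n\lambda-\lambda,\lambda)$ and $\varphi(g(y))\ne0$, then $\varphi(g)\in B_0^\times\tau_\lambda$. Apply this to $\tau_\alpha\tau_{\lambda-\alpha}$ and to the $X_{n\alpha}$-coefficient of $\mathrm{Ad}(g)X_\alpha$. Since $\mathfrak L$ is $\mathrm{Ad}(g)$-stable, we get
$$\tau_\alpha\tau_{\lambda-\alpha}\in B_0^\times\tau_\lambda,\qquad M_\alpha\tau_\alpha\subset M_{n\alpha}.\tag{4}$$

**Step 3: we claim that**
$$\mathcal M_{\lambda-n\lambda}\,\tau_\lambda\subset B_0.\tag{5}$$
Consider $c_1\cdots c_k\tau_\lambda$ with $c_i\in M_{\alpha_i}$ and $\sum\alpha_i=\lambda-n\lambda$. We use induction on $k$, for all $\lambda$ at once.

By (4), replacing $(c_i,\alpha_i,\lambda)$ by $(c_i\tau_{\alpha_i},n\alpha_i,\lambda-\alpha_i)$ gives an expression of the same form and changes its value by a unit of $B_0$. Iterating this and using (2), we can lower $k$ unless
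$$(n^e\alpha_i,\alpha_j)\ge0\qquad\text{for all }e\text{ and all }i\ne j.$$

Assume these inequalities. The element $n$ acts on $X^*(\hat T)$ with finite order. The $n$-averages of the $\alpha_i$ have sum zero and pairwise nonnegative inner products, so they all vanish. The inequalities are therefore equalities. Thus the spans $N_i$ of the $n$-orbits of the $\alpha_i$ are mutually orthogonal.

The orthogonal projection $\lambda_i$ of $\lambda$ to $N_i$ satisfies $n\lambda_i=\lambda_i-\alpha_i$. Comparing lengths gives $\langle\lambda,\alpha_i^\vee\rangle=1$. Hence
$$n\lambda=s_{\alpha_1}\cdots s_{\alpha_k}\lambda.$$
So $n$ preserves the class of $V_\lambda$, and $X_{\alpha_1}\cdots X_{\alpha_k}$ maps its line of weight $n\lambda$ isomorphically onto its line of weight $\lambda$. Consequently $c_1\cdots c_k\tau_\lambda$ is a nonzero constant times
$$\operatorname{tr}\bigl(p_\lambda\,(c_1X_{\alpha_1})\cdots(c_kX_{\alpha_k})\,g\mid V_\lambda\bigr).$$
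This lies in $B_0$ by (1). The argument includes $k=0$, so (5) is proved.

**Step 4: conclusion.** Let $\varphi$ have type $(\mu,\lambda)$. By (3) and (5), $\mathcal M_{-\mu}\varphi(g)\subset B_0$ if $g$ is $n$-good, and $\varphi(g)\in\mathcal M_\mu$ if $g$ is 1-good.

The closure $\mathcal H$ of $\Xi_0(y)$ is irreducible by (b). So every element of $\Xi_0$ is a product of two 1-good elements. The element $g_0(y)$ normalizes $\mathcal H$. By conjugacy of maximal tori, $g_0(y)\mathcal H$ contains some $n$ normalizing $\hat T$. So $g_0$ is an $n$-good element times an element of $\Xi_0$.

Substituting these products into $P$, we may assume that $g_0$ is $n$-good and the other $g_i$ are 1-good. Now $P$ is a sum of products $\varphi_0\otimes\cdots\otimes\varphi_r$ of types $(\mu_i,\lambda_i)$ with $\sum\mu_i=0$. Each product has its value in $\varphi_0(g_0)\mathcal M_{-\mu_0}\subset B_0$. ∎

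### Generic elements

Fix a faithful representation $V$ of $\mathcal G$ so large that the functions $g\mapsto\operatorname{tr}(ug\mid V)$, with $u\in\mathrm{End}_{\hat G}(V)$, generate $\mathbb C[\mathcal G]^{\hat G}$. Put $N=|\Omega|$ and
$$d=\prod_{\lambda\ne\mu}\bigl(1-e^{N(\lambda-\mu)}\bigr)=\sum_\nu d_\nu e^\nu,$$
where the product is over ordered pairs of distinct weights of $V$.

We regard $d$ as a $\mathcal G$-invariant function on $\hat G$. On the compact torus it is nonnegative and not identically zero, so its constant term $d_0$ is positive. Call $g\in\hat G$ *generic* if $d(g)\ne0$. In that case $g$ and $g^N$ are strongly regular semisimple and separate the weights of $V$.

**Lemma 3.3.** *Let $\mathcal H\subset\hat G$ be a closed subgroup containing a maximal torus. Then $|\pi_0(\mathcal H)|$ divides $N$. If $g\in\mathcal H$ is generic, its centralizer in $\hat G$ lies in $\mathcal H^0$.*

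*Proof.* The group $\pi_0(\mathcal H)$ is a subquotient of $\Omega$. So $g^N$ lies in a maximal torus of $\mathcal H^0$. That torus is the centralizer of $g^N$ in $\hat G$. ∎

We return to our finite set of families.

**Proposition 3.4.** *Suppose $\iota\in W_{K_E}$ has degree zero and every $\sigma_i(\iota)$ is generic. Let $\mathcal H_i$ be the Zariski closure of the group generated by $\sigma_i(\Gamma_{K_E})$ and the maximal torus containing $\sigma_i(\iota)$. Suppose every $\mathcal H_i$ is connected.*

*Then $P(\sigma(w_1),\dots,\sigma(w_n))\in B_0$ whenever $P$ is $\hat G$-invariant and the $w_j$ generate a cyclic subgroup of $\mathrm{Gal}(K_E/K)$.*

*Proof.* By Lemma 3.1, $B_0$ contains the idempotents that separate the different $\hat G$-classes of the $\sigma_i(\iota)$. After conjugating the families, we may therefore assume that all $\sigma_i(\iota)$ equal one $t\in\hat T$. Then $Y_i\subset\hat T$.

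Let $\Xi$ be generated by $\sigma(W_K)$ and $\hat T(\mathbb C)$. On $V$, each element of $\hat T(\mathbb C)$ is a linear combination of powers of $t$. So each element of $\Xi$ acts as a linear combination of elements of $\sigma(W_K)$. Lemma 3.1 and the choice of $V$ give hypothesis (a) of Proposition 3.2.

At a point of $Y_i$, the closure of $\Xi_0$ is generated by $\mathcal H_i$ and conjugates of $\hat T$. This gives (b).

Finally, write $w_j=w_0^{k_j}w_j'$ with a single $w_0\in W_K$ and with $w'_j\in W_{K_E}$, and apply Proposition 3.2. ∎

## 4. Reductions and globalization

### 4.1. Two reductions

*We may assume that $\eta$ comes from a finite Galois group.* Write $\eta(w)=n(w)\rtimes w$. On $W_E$, the map $n$ is a $W_F$-equivariant homomorphism to $Z(\hat H)$ with finite image on inertia. For a Frobenius lift $\Phi$ and sufficiently divisible $k$, we therefore have $n(\Phi^k)=a^k$ with $a\in(Z(\hat H)^{\Gamma_F})^0$. Twisting $\eta$ by $a^{-\deg}$ makes it come from a finite group $A=\mathrm{Gal}(F'/F)$, with $F'\supset E$. By (T) and (P), the twist does not affect Theorem A.

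*We may assume that $\mathfrak e$ is elliptic.* In general, $\mathfrak e$ is an elliptic datum for a Levi subgroup $M^*$ of $G^*$.

Suppose $M^*$ corresponds to a Levi subgroup $M$ of $G$. Then $O^{\mathfrak e}_\gamma(f)$ is the corresponding expression for the constant term $f_M$. By (P), the functions $(z_G*f)_M$ and $z_M*f_M$ have equal traces. By (D) they have equal orbital integrals. So the theorem for $M$ implies it for $G$.

Otherwise $O^{\mathfrak e}_\gamma$ vanishes identically. The assertion is then the theorem for the trivial datum of $H$, applied to the pair $(0,f^H)$.

### 4.2. Global data

By Krasner's lemma, $F'/F$ is a completion of a Galois extension of global function fields with group $A$. Base change by a cubic extension in which the given place splits completely. This gives $K'/K$ with group $A$ and three places $v,v_1,v_2$ at which the completion is $F'/F$. Let $K_E\subset K'$ correspond to $E$.

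The data $G^*,H,s,\eta$ are now defined over $K$. By (C), there is an inner form $G$ of $G^*$ over $K$ that is the given group at $v$ and is quasi-split outside $\{v,v_1\}$.

Let $D$ be a complex diagonalizable group with an action of $A$. A class in $H^1(W_K,D)$ that is trivial at almost all places is inflated from $A$. If it is also trivial at $v_2$, it is trivial. This has two consequences.

1. By (C), the Hasse principle holds for $G$, $G_{\rm ad}$, $H$ and their inner forms.
2. $H(K)$ is dense in $H(K_v)\times H(K_{v_1})$.

For the second, let $T_0$ be a maximal torus in a Borel subgroup of $H$. By the Langlands correspondence for tori and the remark above, a character of $T_0(K_v)\times T_0(K_{v_1})$ trivial on $T_0(K)$ is trivial. This gives density for $T_0$, and the big cell gives it for $H$.

Put $\mathfrak c_H=T_0/\Omega_H$ and $\mathfrak c_G=T_0/\Omega$. Strongly regular stable classes are determined by their images in these affine varieties, and $\mathfrak c_H\to\mathfrak c_G$ is finite.

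### 4.3. A ramification bound

For strongly regular $\delta$ with centralizer $T$, and Galois-invariant $\kappa\in\hat T$, put $O_\delta^\kappa=\sum_{\delta'}\langle\mathrm{inv}(\delta,\delta'),\kappa\rangle O_{\delta'}$. The following is a variant of [Ko, Proposition 7.5].

**Lemma 4.1.** *Let $k$ be a completion of $K$ and $\varphi\in C_c^\infty(G(k))$. There is an open subgroup $I'\subset I_k$ such that, whenever $O^\kappa_\delta(\varphi)\ne0$, the group $I'$ acts on $\hat T$ through the Weyl group of $Z_{\hat G}(\kappa)^0$. If $G_k$ is unramified and $\varphi$ is spherical, one can take $I'=I_k$.*

*Proof.* Fix a maximal torus $T'\subset G_k$. Put $G_1=(G\times T')/Z(G)$ and $D=G_1/G$. The center of $G_1$ is a torus, so semisimple centralizers in $\hat G_1$ are connected.

Let $T_1\subset G_1$ be the centralizer of $T$. Lift $\kappa$ to $\kappa_1\in\hat T_1$, and put $a(w)=w(\kappa_1)/\kappa_1\in\hat D$. Up to sign, conjugation by $g\in G_1(k)$ translates the classes in the stable class of $\delta$ by the image of $g$ under
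$$G_1(k)\to D(k)\to H^1(k,T).$$
So it multiplies $O^\kappa_\delta$ by $\chi(g)^{\pm1}$, where $\chi$ is the character of $D(k)$ with parameter $a$.

The function $\varphi$ is invariant under an open subgroup of $G_1(k)$, and $G_1\to D$ is smooth. Hence $\chi$ is trivial on an open subgroup depending only on $\varphi$. So $a$ is trivial on an open $I'\subset I_k$ depending only on $\varphi$. Shrink $I'$ so that it acts trivially on $\hat G_1$. Then $I'$ acts on $\hat T_1$ by Weyl elements fixing $\kappa_1$, and connectedness of the centralizer gives the claim.

In the spherical case, take for $T'$ a torus of a Borel subgroup over $\mathcal O_k$. By the Cartan decomposition, $\varphi$ is invariant under the integral points of $(T'\times T')/Z(G)$. These surject onto $D(\mathcal O_k)$ by Lang's theorem. So $a$ is unramified. ∎

## 5. The test functions

Let $f$ and $f^H$ match, and let $z$ be cyclic. The function
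$$\epsilon(\gamma)=O^{\mathfrak e}_\gamma(z_G*f)-SO_\gamma(z_H*f^H)$$
is locally constant on the strongly $G$-regular set of $H(K_v)$. **Suppose that $\epsilon\ne0$.** We construct adelic functions $\mathbf f=\bigotimes f_x$ and $\mathbf f^H=\bigotimes f_x^H$, starting with $f_v=f$ and $f_v^H=f^H$.

**Step 1: the place $v_1$.** Choose an elliptic maximal torus of $H_{v_1}$ [DB, §2.4]. Since $\mathfrak e$ is elliptic at $v_1$, the torus is anisotropic modulo $Z(G)$. By (C) it transfers to $G_{v_1}$. In this torus, choose a nonempty compact open set $\omega$ of strongly $G$-regular elements that injects into $\mathfrak c_G(K_{v_1})$.

Each $\gamma\in\omega$ is related to the same number $n_1$ of conjugacy classes $\delta$ in $G(K_{v_1})$. Choose $f_{v_1}$ supported on these classes, with
$$O_\delta(f_{v_1})=n_1^{-1}\Delta(\gamma,\delta)^{-1}.$$
Define $f^H_{v_1}$ in the same way, with $(G,\Delta)$ replaced by $(H,1)$. Then
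$$O^{\mathfrak e}_\gamma(f_{v_1})=SO_\gamma(f^H_{v_1})=1\qquad(\gamma\in\omega).\tag{6}$$
By (T), (C) and orthogonality of characters, $O^\kappa_\delta(f_{v_1})$ vanishes unless $\kappa\in sZ(\hat G)^A$. Likewise, $O_\gamma^\kappa(f_{v_1}^H)$ vanishes unless $\kappa\in Z(\hat H)^A$.

**Step 2: the set $S$.** By §4.2, choose $\gamma_1\in H(K)$ with $\epsilon(\gamma_1)\ne0$ that is conjugate into $\omega$ at $v_1$. Choose a finite set $S\supset\{v,v_1,v_2\}$ outside which all data are unramified, the transfer factors are canonical, and $\gamma_1\in H(\mathcal O_x)$.

For $x\in S\setminus\{v,v_1\}$, the group $G_x$ is quasi-split. So we can choose matching functions $f_x,f_x^H$ with strongly regular support and $SO_{\gamma_1}(f_x^H)\ne0$.

For each $x\in S$, choose an open subgroup $I'_x\subset I_{K_x}$ with the following properties.

- It acts trivially on $K'$.
- It satisfies Lemma 4.1 for $f_x$, and also for $z_G*f$ if $x=v$.
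- It is killed by the parameters of all representations in the finitely many Bernstein components on which $f_x$ or $f_x^H$ is nonzero.

For $x\notin S$, put $I'_x=I_{K_x}$.

**Step 3: the set $U$.** Consider the Galois extensions $L/K_E$ of degree at most $N$ on which all conjugates of all the $I'_x$ act trivially. Their discriminants are bounded, so there are finitely many. By Chebotarev's theorem, there is a finite set $U$ of places of $K$, disjoint from $S$ and split in $K_E$, such that:

$(*)$ *if such an $L$ is split at every place above $U$, then $L=K_E$.*

At $u\in U$, both $G$ and $H$ are split. Let $f_u$ be the spherical function with Satake transform $d$, and put $f_u^H=b(f_u)$. The Satake transform of $f_u^H$ is a translate of $d$, so it has constant term $d_0$. Hence $SO_\gamma(f_u^H)=d_0\ne0$ for strongly regular $\gamma\in T_0(\mathcal O_u)$.

**Step 4: the element $\gamma_0$.** Choose a place $\infty\notin S\cup U$ that splits in $K'$. Apply strong approximation [Pr] away from $\infty$ to the simply connected group $H_{\rm sc}$. It gives $\gamma_0\in\gamma_1\cdot\operatorname{im}H_{\rm sc}(K)$ such that:

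- $\gamma_0$ is so close to $\gamma_1$ at $S$ that it has the properties of $\gamma_1$ listed in Step 2 at those places;
- $\gamma_0\in H(\mathcal O_x)$ for $x\notin S\cup\{\infty\}$;
- at each $u\in U$, $\gamma_0$ is conjugate to a regular element of $T_0(\mathcal O_u)$.

The last condition is open. It is nonempty because $H(\mathcal O_u)=T_0(\mathcal O_u)\cdot\operatorname{im}H_{\rm sc}(\mathcal O_u)$.

A spherical function on $H(K_\infty)$ whose Satake transform is an irreducible character is nonnegative, and it is positive on the double coset of the highest weight [Lu]. Every irreducible representation of $\hat H$ occurs in a representation of $\hat G$. So there is a spherical $f_\infty$ such that $f_\infty^H=b(f_\infty)$ is nonnegative and is positive at $\gamma_0$. In particular, $SO_{\gamma_0}(f_\infty^H)\ne0$.

**Step 5: the place $x_0$.** Let $\mathcal C$ be the set of points of $\mathfrak c_H(K)$ lying in the image of $\omega$ at $v_1$. By (C), these are stable classes in $H(K)$. They have distinct images in $\mathfrak c_G(K)$.

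Let $\mathcal C_0\subset\mathcal C$ consist of those $\gamma$ that are integral outside $S\cup U\cup\{\infty\}$, satisfy $\epsilon(\gamma)\ne0$, and satisfy $SO_\gamma(f_x^H)\ne0$ for all $x\ne v$ in $S\cup U\cup\{\infty\}$. This set contains $\gamma_0$. It lies in a compact subset of $\mathfrak c_H(\mathbb A)$, so it is finite.

Choose a new place $x_0$ that splits in $K'$ and splits the centralizers of all $\gamma\in\mathcal C_0$. Let $k_0$ be its residue field. Represent each $\gamma\in\mathcal C_0$ in $T_0(\mathcal O_{x_0})$, with reduction $t_\gamma\in T_0(k_0)$, and write $t_0=t_{\gamma_0}$. If $k_0$ is large, the $t_\gamma$ lie in distinct free $\Omega$-orbits.

Identify $X^*(\hat T)=X_*(T_0)$. Choose $\zeta\in k_0^\times$ such that, for every $\nu\ne0$ with $d_\nu\ne0$, the element $t_0\nu(\zeta)$ has trivial stabilizer in $\Omega$ and lies in none of the orbits $\Omega t_\gamma$. The number of excluded $\zeta$ is bounded independently of $x_0$. So this is possible when $k_0$ is large.

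Let $\mathcal I\subset G(K_{x_0})$ be the standard Iwahori subgroup, with pro-$p$ radical $\mathcal I^+$. For $t\in T_0(k_0)$ with trivial stabilizer, put $e_t^G=\mathrm{vol}(\mathcal I)^{-1}1_{t\mathcal I^+}$, and define $e_t^H$ similarly.

Every element of $t\mathcal I^+$ is $\mathcal I^+$-conjugate to a lift of $t$ in $T_0(\mathcal O_{x_0})$. So $O_\delta(e^G_t)$ is 1 on the conjugates of these lifts and 0 elsewhere. By (T), the following functions match:
$$f_{x_0}=\sum_\nu d_\nu\,e^G_{t_0\nu(\zeta)},\qquad f^H_{x_0}=\sum_{r\in\Omega_H\backslash\Omega}\sum_\nu d_\nu\,e^H_{r(t_0\nu(\zeta))}.$$
They have two properties.

(i) For $\gamma\in\mathcal C_0$, the integral $SO_\gamma(f^H_{x_0})$ equals $d_0$ if $\gamma=\gamma_0$, and 0 otherwise. This follows from the choice of $\zeta$.

(ii) Let $\iota\in I_{K_{x_0}}$ map to $\zeta$ under class field theory. If $f_{x_0}$ or $f_{x_0}^H$ acts nontrivially on a representation of finite length, then some constituent has a parameter $\phi$ with $\phi(I_{K_{x_0}})$ abelian and $\phi(\iota)$ generic.

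To prove (ii), consider the $\mathcal I^+$-invariants on which $T_0(k_0)$ acts by a character $\theta$. There, either function acts by a multiple of
$$\sum_\nu d_\nu\theta(\nu(\zeta))=d(\hat\theta(\zeta)),$$
where $\hat\theta:k_0^\times\to\hat T$ is dual to $\theta$. An irreducible representation containing $(\mathcal I,\theta)$ is a constituent of a principal series induced from an extension of $\theta$ [Ro]. By (P), its parameter restricts to $\hat\theta$ on inertia. This gives (ii).

At all remaining places we take the units of the spherical Hecke algebras. Their stable orbital integrals at $\gamma_0$ are positive. By (i),
$$\epsilon(\gamma)\prod_{x\ne v}SO_\gamma(f_x^H)\ne0\quad\text{for exactly one }\gamma\in\mathcal C,\text{ namely }\gamma_0.\tag{7}$$

## 6. The geometric comparison

Let $Z_0$ be the maximal split central torus of $G$. It is also that of $H$. For $M=G$ or $H$, put
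$$J^M(\varphi)=|\pi_0(Z(\hat M)^A)|^{-1}\int_{M(K)Z_0(\mathbb A)\backslash M(\mathbb A)}\ \sum_{\delta\in M(K)}\varphi(g^{-1}\delta g)\,dg.$$

Let $\mathbb T$ be the spherical Hecke algebra of $G$ outside $S\cup U\cup\{\infty,x_0\}$. Let $\varphi$ be either $z_G*\mathbf f$, or $h*\mathbf f$ for a pure tensor $h\in\mathbb T$. Let $\varphi^H$ be $z_H*\mathbf f^H$ or $b(h)*\mathbf f^H$ accordingly. Here $z_G$ and $z_H$ act at $v$.

**Proposition 6.1.** *There are constants $a(\gamma)>0$, independent of these choices, such that*
$$J^G(\varphi)=\sum_{\gamma\in\mathcal C}a(\gamma)\prod_xO^{\mathfrak e}_\gamma(\varphi_x),\qquad J^H(\varphi^H)=\sum_{\gamma\in\mathcal C}a(\gamma)\prod_xSO_\gamma(\varphi^H_x).$$

*Proof.* We follow the pre-stabilization of Langlands and Kottwitz.

**Fourier inversion.** By the choice at $v_1$, only strongly regular elliptic $\delta$ contribute. Only finitely many stable classes contribute, since $\mathfrak c_G(K)$ is discrete in $\mathfrak c_G(\mathbb A)$.

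Fix one, with centralizer $T$. At almost every $x$, its local stable class meets $G(\mathcal O_x)$ in a single $G(\mathcal O_x)$-orbit, by Lang's theorem and Hensel's lemma. The groups $H^1(K_x,T)$ and $\ker^1(K,T)$ are finite. So all sums below are finite, and the integral converges absolutely.

The rational classes in the stable class form $\ker(H^1(K,T)\to H^1(K,G))$. By (C) and the Hasse principle for $G$, this set maps onto the kernel of
$$\bigoplus_x\ker\bigl(H^1(K_x,T)\to H^1(K_x,G)\bigr)\longrightarrow\pi_0(\hat T^{\Gamma_K})^D,$$
with fibers of size $|\ker^1(K,T)|$. By Fourier inversion, the stable class contributes
$$\frac{a(T)}{|\pi_0(Z(\hat G)^A)|}\sum_{\kappa\in\pi_0(\hat T^{\Gamma_K})}\prod_xO^\kappa_\delta(\varphi_x),\tag{8}$$
where
$$a(T)=\frac{|\ker^1(K,T)|}{|\pi_0(\hat T^{\Gamma_K})|}\,\mathrm{vol}\bigl(T(K)Z_0(\mathbb A)\backslash T(\mathbb A)\bigr).$$

The same formula holds for $H$. There, Step 1 leaves only $\kappa\in Z(\hat H)^A$. This proves the formula for $J^H$, with $a(\gamma)=a(H_\gamma)$.

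**Only $H$ contributes to $J^G$.** Suppose (8) is nonzero. Fix a place of $K^{\rm sep}$ above $v_1$. Choose $t\in T_0(K^{\rm sep})$ over the image of $\delta$ in $\mathfrak c_G$, such that its image in $\mathfrak c_H$ comes from $\omega$ at that place. This determines $t$ up to $\Omega_H$.

The Galois conjugates of $t$ define a cocycle $\rho:\Gamma_K\to\Omega$, and $T$ is the twist of $T_0$ by $\rho$. We have $\rho(\Gamma_{K_{v_1}})\subset\Omega_H$.

By Step 1, only $\kappa\in sZ(\hat G)^A$ contribute. So $s\in\hat T^{\Gamma_K}$, which means that $\rho$ takes values in the stabilizer $\Omega_s$ of $s$. Since $T$ is elliptic, (8) equals
$$a(T)\prod_xO^s_\delta(\varphi_x).\tag{9}$$

The homomorphism $\Gamma_{K_E}\to\Omega_s/\Omega_H$ induced by $\rho$ cuts out an extension $L/K_E$ of degree at most $N$. Every $I'_x$ acts trivially on $L$. For $x\ne x_0$ this follows from Lemma 4.1, and at $x_0$ the torus $T$ is split.

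Suppose $L$ is not split above some $u\in U$. Then $(T,s)$ defines an unramified endoscopic datum of the split group $G_u$. Its Satake parameters lie in a non-identity component of $Z_{\hat G}(s)$. By Lemma 3.3, $d$ vanishes on that component. Applying (FL) to this datum gives $O^s_\delta(f_u)=0$, a contradiction.

By $(*)$ we get $L=K_E$. Since $\Gamma_K=\Gamma_{K_E}\Gamma_{K_{v_1}}$, the cocycle $\rho$ takes values in $\Omega_H$. So $t$ defines a unique $\gamma\in\mathcal C$. By the product formula, (9) equals $a(\gamma)\prod_xO^{\mathfrak e}_\gamma(\varphi_x)$.

**Every $\gamma$ with a nonzero term arises.** Let $\gamma\in\mathcal C$ have related elements in $G(K_x)$ for every $x$. Embed $T=H_\gamma$ in $G^*$, and put $T_{\rm ad}=T/Z(G)$. The class of $G$ in $H^1(K,G^*_{\rm ad})$ lifts locally to classes $\xi_x\in H^1(K_x,T_{\rm ad})$. We take $\xi_x$ trivial outside $\{v,v_1\}$.

The torus $T_{\rm ad}$ is anisotropic at $v_1$. By (C), some $\xi\in H^1(K,T_{\rm ad})$ has component $\xi_x$ for all $x\ne v_1$. Its image in $H^1(K,G^*_{\rm ad})$ agrees with the class of $G$ away from $v_1$. It also agrees at $v_1$, by (C), since the decomposition group there is $A$. By the Hasse principle the two classes are equal. So $\gamma$ is related to an element of $G(K)$. ∎

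## 7. Proof of Theorem A

**The relevant families.** Consider the representations $\mathrm{Ind}(\Pi\otimes\chi)$ of $G(\mathbb A)$. Here $\Pi$ is cuspidal on a Levi subgroup $M$ and has central character of finite order, and $\chi$ is the unramified character given by a point of $(Z(\hat M)^A)^0$.

By Harder's finiteness theorem for cusp forms, $\mathbf f$ acts nontrivially on some member of only finitely many such families. By (P), each of these gives a family $(\sigma_i,Y_i)$ in the sense of §3. Do the same for $H$ and $\mathbf f^H$, and compose with $\eta$. We use the union of these two finite sets of families, with values in $\mathcal G$.

Let $\Sigma$ contain $S\cup U\cup\{\infty,x_0\}$ and all places where some $\sigma_i$ ramifies.

**Their monodromy is connected.** By property (ii), each $\sigma_i(\iota)$ is generic. So the group $\mathcal H_i$ of Proposition 3.4 is defined, and it contains $Y_i$. The surjection $\Gamma_{K_E}\to\pi_0(\mathcal H_i)$ cuts out an extension $L/K_E$ of degree at most $N$. We check the conditions of $(*)$. Each check applies to all conjugates of the local group in question.

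- For $x\ne x_0$, the local semisimple parameter is trivial on $I'_x$. So $\sigma_i(I'_x)$ is unipotent and lies in $\mathcal H_i^0$.
- At $x_0$, the group $\sigma_i(I_{K_{x_0}})$ is abelian, by (ii) and Grothendieck's monodromy theorem. It contains a generic element, so it lies in $\mathcal H_i^0$ by Lemma 3.3.
- At $u\in U$, the test function acts nontrivially on some member $\sigma_{i,a}$. So $\sigma_{i,a}(\mathrm{Fr}_u)$ is generic and lies in $\mathcal H_i^0$. Since $a\in\mathcal H_i^0$, so does $\sigma_i(\mathrm{Fr}_u)$.

By $(*)$, $L=K_E$. Thus every $\mathcal H_i$ is connected.

**Replacing $z$ by a Hecke operator.** Proposition 3.4 shows that $z(\sigma|_{W_{K_v}})\in B_0$. By the Satake isomorphism, some $h\in\mathbb T$ takes the same value as $z$ on every member of every family.

It follows that $z_G*\mathbf f-h*\mathbf f$ annihilates every representation induced from cuspidal data. Hence it annihilates every irreducible automorphic representation. By the spectral decomposition [MW], it annihilates $L^2(G(K)\backslash G(\mathbb A))$. Its kernel function is therefore identically zero. The same holds on $H$. Thus
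$$J^G(z_G*\mathbf f)=J^G(h*\mathbf f),\qquad J^H(z_H*\mathbf f^H)=J^H(b(h)*\mathbf f^H).$$

The two right sides are equal. This follows from Proposition 6.1, using (6) at $v_1$, the hypothesis at $v$, the choices of §5, and (FL).

So the two left sides are equal. By Proposition 6.1 again,
$$\sum_{\gamma\in\mathcal C}a(\gamma)\,\epsilon(\gamma)\prod_{x\ne v}SO_\gamma(f^H_x)=0.$$
This contradicts (7). Hence $\epsilon=0$, which proves Theorem A. ∎

## 8. Proofs of the corollaries

Theorem A extends at once to the algebra $\mathcal Z$ generated by the cyclic excursion functions.

**Proof of Corollary B.** Let $f$ have elliptic strongly regular support. It has a transfer $f^H$, and $\Theta(f^H)$ does not depend on the choice of $f^H$.

The trace of $f$ vanishes on properly induced representations. Since the center is compact, [BDK] shows that $\operatorname{tr}\pi(f)\ne0$ for only finitely many irreducible $\pi$.

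Suppose none of these lies in $\Pi_\phi$. Choose $z\in\mathcal Z$ that vanishes on their parameters and has $z(\eta\circ\phi)=1$. By (D), $z_G*f$ has zero orbital integrals. By Theorem A, $z_H*f^H$ has zero stable orbital integrals. Hence
$$\Theta(f^H)=\Theta(z_H*f^H)=0.$$
So the linear form $f\mapsto\Theta(f^H)$ factors through $f\mapsto(\operatorname{tr}\pi(f))_\pi\in\bigoplus_{\pi\in\Pi_\phi}\mathbb C$. This is the assertion. ∎

**Proof of Corollary C.** Extend $R^G_j$ and $R^H_{j'}$ linearly to all functions $c$ on $\bar T(\mathbb F_q)$. Fix $\gamma$ and put
$$\Lambda(c)=O^{\mathfrak e}_\gamma(R^G_j(c))-\sum_{j'}SO_\gamma(R^H_{j'}(c)).$$

First let $c=1_t$, where $j(t)$ is strongly regular. By the character formula [DL, Theorem 4.2], $R_j^G(1_t)$ is the inflated characteristic function of the class of $j(t)$, and similarly for $H$. Both terms of $\Lambda(1_t)$ vanish unless the image of $\gamma$ in $\mathfrak c_G$ is integral and reduces to that of $j(t)$. In that case exactly one $j'$ contributes. Both terms then equal 1, by Lang's theorem, Hensel's lemma and (T), as in [KV1, §3]. So these functions match.

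Let $\iota\in I_F$ lift a generator of tame inertia, and let $\hat\theta:I_F\to\hat T$ be the tame parameter of $\theta$. Partition the characters $\theta$ by the $\hat G$-class of $\hat\theta(\iota)$. Each part has at most $|\Omega|$ elements.

For split groups, Eteve [Et, Theorem 2.3.9] shows that the parameter of a depth-zero cuspidal representation is given on inertia by the Deligne–Lusztig series of its type. By (P), this extends to all depth-zero representations. So for each part $\mathfrak p$ there is a function $z(\phi)=P(\phi(\iota))$ that acts on $R^G_j(\theta)$ and all $R^H_{j'}(\theta)$ by 1 if $\theta\in\mathfrak p$, and by 0 otherwise.

Let $\mathrm{pr}_{\mathfrak p}$ be the projection onto the span of $\mathfrak p$. By Theorem A, the function
$$t\longmapsto\Lambda(\mathrm{pr}_{\mathfrak p}1_t)=|\bar T(\mathbb F_q)|^{-1}\sum_{\theta\in\mathfrak p}\theta(t)^{-1}\Lambda(\theta)$$
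vanishes at all strongly regular $t$.

By the uncertainty principle for finite abelian groups, a nonzero combination of at most $|\Omega|$ characters is nonzero on a proportion at least $1/|\Omega|$ of the group. The elements that are not strongly regular form a proportion $O(1/q)$, with a constant depending only on the root datum. So for large $q$ every $\Lambda(\theta)$ is zero. ∎
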